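\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[An exponential polynomial and Eremenko's conjecture]{Eremenko's conjecture fails for an exponential polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eremenko conjectured that the escaping set $I(f)$ of a transcendental entire function $f$ has no bounded components. Mart\'i-Pete, Rempe and Waterman disproved this with a function of infinite order, obtained by approximation theory, and asked whether a counterexample can have finite order. We prove that the exponential polynomial
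\[
f(z)=z+1+e^z+e^{(1/2+ib)(z+i)},\qquad b\ge 1000,
\]
which has order one, is a counterexample: singleton components of $I(f)$ are dense in its Julia set.

We also prove that the strong form of the conjecture, which asks for a curve of escaping points from each escaping point to $\infty$, fails already for $z+e^z$ and for the Newton map of $e^z-1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a transcendental entire function, with iterates $f^n$, $n\ge0$. The plane splits into the {\it Fatou set} $F(f)$, the largest open set on which the iterates form a normal family, and the {\it Julia set} $J(f)$; see~\cite{wB93} for the basic theory. This paper concerns the {\it escaping set}
\[
I(f)=\{z: f^n(z)\to\infty \text{ as } n\to\infty\}.
\]

In 1926 Fatou~\cite{F} noticed that, for certain elementary functions, this set contains curves tending to $\infty$, and he asked how general the phenomenon is. Eremenko~\cite{E} proved that $J(f)=\partial I(f)$ and that $\overline{I(f)}$ has no bounded components. He suggested that every component of $I(f)$ is unbounded, and even that every point of $I(f)$ can be joined to $\infty$ by a curve in $I(f)$. These statements are known as {\it Eremenko's conjecture} and the {\it strong Eremenko conjecture}.

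Two approaches have given positive results. The first restricts the point. Rippon and Stallard~\cite{RS05} showed that the fast escaping set $A(f)$ of Bergweiler and Hinkkanen~\cite{BH} has only unbounded components. In~\cite{RS14} they showed that, when the maximum modulus of $f$ grows regularly, $A(f)$ coincides with the apparently larger quite fast escaping set $Q(f)$. The second approach restricts the function. Rottenfu{\ss}er, R\"uckert, Rempe and Schleicher~\cite{RRRS} proved the strong conjecture for functions of finite order in the class $\mathcal B$ of functions whose singular values form a bounded set.

In full generality both conjectures are false. The strong conjecture was disproved in~\cite{RRRS} by a function of infinite order in $\mathcal B$; see also~\cite{Bi,Br}. Eremenko's conjecture itself was disproved by Mart\'i-Pete, Rempe and Waterman~\cite{MRW,MRW26}, who applied Arakelyan's theorem infinitely many times to construct a function for which $I(f)$ has a singleton component. Their function also has infinite order, and they asked whether there is a counterexample of finite order~\cite[Question~1.15]{MRW}. Bergweiler and Rempe asked the corresponding question for the strong conjecture~\cite[Question~7.8]{BR}.

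These counterexamples were all built for the purpose, so one might still expect the conjectures to hold for elementary functions such as those that Fatou studied. Our main result shows that this is not so.

\begin{theorem}\label{main}
Let $b\ge1000$ and
\begin{equation}\label{fdef}
f(z)=z+1+e^z+e^{(1/2+ib)(z+i)}.
\end{equation}
Then $I(f)$ has a component that consists of a single point. The points that form such components are dense in $J(f)$.
\end{theorem}

{\it Remark.} The function \eqref{fdef} has order and lower order~$1$, so Theorem~\ref{main} answers both questions above. It also follows from \cite[Section~4]{RS14} that $f$ is log-regular and that $Q(f)=A(f)$. Regular growth therefore does not rescue the conjecture for points that escape more slowly. We have not tried to optimise the constant $1000$.\\

For the strong conjecture, the last term in \eqref{fdef} is not needed.

\begin{theorem}\label{strong}
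Let $c\ge0$ and $g(z)=z+c+e^z$. Then there is a point of $I(g)$ that lies on no non-constant curve in $I(g)$. Such points are dense in $J(g)$.
\end{theorem}

The substitution $z\mapsto i\pi-z$ conjugates $g$ to $z-c+e^{-z}$. For $c=1$ this is the Newton map of $e^z-1$, which differs from Fatou's function $z+1+e^{-z}$ only by a sign.

We now describe the proof of Theorem~\ref{main}. Far to the left, $f$ is close to the translation $z\mapsto z+1$ near each line $\im z=2\pi m$, $m\ge0$. We choose an orbit that runs to the right along the real axis for a long time, is then thrown far to the left at height $2\pi m$, drifts back to the right at that height, and returns to the positive real axis. It then repeats this with $m+1$ in place of $m$.

The last term in \eqref{fdef} provides wedge-shaped barriers, which move with the translation and which force any connected set of escaping points containing our point to follow the same route. A second point of such a set can never lie to the left of the origin as it starts along the real axis, apart from finitely many times, since it would then drift through the origin. We deduce that it must eventually be ahead of our point in every round. This is impossible, because each throw to the left reverses the order of the two points.

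The general plan of enclosing an escaping point by non-escaping curves, while other enclosed points return to a bounded set, comes from~\cite{MRW}. The moving barriers are what allow us to carry it out for a function given in advance. The proof of Theorem~\ref{strong} uses the kind of folding that produces indecomposable continua for exponential maps~\cite{D,DJM} and, as Fagella and Jov\'e showed~\cite{FJ}, in the boundary of a Baker domain of $z+e^{-z}$. We make a folded continuum escape, and we study it through a one-dimensional model, in the spirit of~\cite{R}.

The paper is organised as follows. Section~\ref{basics} contains estimates for $f$ in the region where the last term of \eqref{fdef} is small, and Section~\ref{barriers} introduces the barriers. We prove Theorem~\ref{main} in Section~\ref{proofmain}. Section~\ref{proofstrong}, which can be read almost independently, contains the proof of Theorem~\ref{strong}.

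\section{Basic properties of $f$}\label{basics}

In Sections~\ref{basics}--\ref{proofmain}, $f$ is the function \eqref{fdef} and $b\ge 1000$ is fixed. We always write $z=x+iy$, and we put
\[
E(z)=e^{(1/2+ib)(z+i)},\qquad \xi(z)=x+\frac{y}{2b},\qquad \eps=10^{-3}.
\]
The function $\xi$ is real-linear, and
\begin{equation}\label{E}
\log|E(z)|=\tfrac12x-b(y+1),\qquad \arg E(z)\equiv b\,\xi(z)+\tfrac12 \pmod{2\pi}.
\end{equation}
In particular, for $y\ge-\frac12$,
\begin{equation}\label{small}
|E(z)|,\,|E'(z)|\le\eps e^{x/2}\le\tfrac12\eps(1+e^x)
\quad\text{and}\quad |f(z)-z|\le2+2e^x.
\end{equation}
Also, uniformly in any horizontal strip,
\begin{equation}\label{asymp}
f(z)e^{-z}\to1\quad\text{and}\quad f'(z)e^{-z}\to1\quad\text{as }x\to+\infty.
\end{equation}

We use the closed strips $S(h)=\{z:|y-h|\le\frac12\}$, $h\in\R$, and the tapered open strips
\[
\Sigma_m=\{z:|y-2\pi m|<\sigma(x)\},\quad\text{where }\sigma(x)=\tfrac12-\tfrac14\min\{1,e^{x/2}\}.
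\]
Note that $\sigma$ is non-increasing and $\frac14\le\sigma<\frac12$.

\begin{lemma}\label{strip}
Let $m\ge0$ be an integer.
\begin{itemize}
\item[(a)] If $z\in S(2\pi m)$, then
\[
\re f(z)\ge x+0.9,\qquad \xi(f(z))\ge\xi(z)+0.9,
\]
\[
|\arg f'(z)|\le0.6,\qquad \re f'(z)\ge1+\tfrac12e^x-\eps e^{x/2}.
\]
In particular, $\re f'(z)\ge2$ if also $x\ge1$.
\item[(b)] If $y=2\pi m\pm\sigma(x)$, then
\[
\pm(\im f(z)-2\pi m)\ge\max\{\sigma(\re f(z)),\,\tfrac15e^x\}.
\]
\item[(c)] Every point of $\Sigma_m$ has a preimage in $\Sigma_m$.
\end{itemize}
\end{lemma}

\begin{proof}
In $S(2\pi m)$ we have $|\arg e^z|\le\frac12$. Hence $\re e^z$ and $\xi(e^z)$ are at least $\frac12e^x$, while $|\arg(1+e^z)|\le\frac12$ and $|1+e^z|\ge\frac12(1+e^x)$. Part~(a) now follows from \eqref{small}.

In part~(b) the left-hand side is at least
\[
\sigma(x)+e^x\sin\tfrac14-\eps e^{x/2},
\]
which exceeds $\frac15e^x$. If $x\ge-1$, then it also exceeds $\sigma(x)\ge\sigma(\re f(z))$. If $x<-1$, then we use instead that, by part~(a),
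\[
\sigma(x)-\sigma(\re f(z))\ge\tfrac14(e^{0.45}-1)e^{x/2}>\eps e^{x/2}.
\]

By part~(a) and \eqref{small}, $f(z)\to\infty$ as $z\to\infty$ in $\Sigma_m$, and by part~(b), $f(\partial\Sigma_m)$ does not meet $\Sigma_m$. So $f(\Sigma_m)\cap\Sigma_m$ is both open and closed in $\Sigma_m$. It contains $f(2\pi im)$, and part~(c) follows.
\end{proof}

Next we show that a passage along one of these strips, however long, cannot bring two points much closer together.

\begin{lemma}\label{nocontr}
Let $m\ge0$. If $f^j(z),f^j(w)\in S(2\pi m)$ for $0\le j<n$, then
\[
|f^n(w)-f^n(z)|\ge\tfrac12|w-z|.
\]
\end{lemma}

\begin{proof}
At step $j$ the difference of the two points is multiplied by the mean value $\alpha_j$ of $f'$ on the segment that joins them. Let $u_j$ be the larger of their real parts. If $u_j\le0$, then $\re\alpha_j\ge1-\eps e^{u_j/2}$, by Lemma~\ref{strip}(a). If $u_j>0$, then $\re\alpha_j\ge1$, because $\frac12e^x-\eps e^{x/2}>0$ for $x\ge-1$ and
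\[
\int_{-1}^0\tfrac12e^x\,dx>\int_{-\infty}^0\eps e^{x/2}\,dx.
\]
Since $u_{j+1}\ge u_j+0.9$, we obtain $\prod_j|\alpha_j|\ge1-\eps/(1-e^{-0.45})>\frac12$.
\end{proof}

The strips $S(2\pi m)$ are separated from each other by curves of non-escaping points.

\begin{lemma}\label{walls}
Let $m\ge1$. Any connected subset of $I(f)$ that meets $S(2\pi m)$ is contained in $\{z:|y-2\pi m|<4\}$.
\end{lemma}

\begin{proof}
Let $h$ be a positive odd multiple of $\pi$. As $\pi+\frac12<4$, it is enough to find a simple curve in $S(h)\setminus I(f)$ along which the real part runs from $-\infty$ to $+\infty$. We work with the conjugate map
\[
f_h(z)=f(z+ih)-ih=z+1-e^z+E(z+ih),
\]
to whose last term \eqref{small} applies for $|y|\le 1$. The disc $D=\{z:|z|\le0.6\}$ is mapped into itself, since $e^{0.6}-1.6+2\eps<0.6$.

If $x\le-\frac12$ and $|y|\le\frac12$, then
\[
\tfrac13\le\re f_h(z)-x\le1+\eps\quad\text{and}\quad|\im f_h(z)|\le|y|+\eps e^{x/2}.
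\]
So an orbit that starts in $(-\infty,-\frac12]$ reaches a point with $-\frac12<x\le\frac12+\eps$ and $|y|\le\eps/(1-e^{-1/6})<0.01$, and this point lies in $D$. Hence no point of $(-\infty,\frac12]$ escapes under $f_h$.

Now let $x\ge\frac12$. For $|y|\le\frac14$ we have
\[
\frac{\partial}{\partial y}\im f_h(z)=\re f_h'(z)\le1-e^x\cos\tfrac14+\eps e^{x/2}\le-\tfrac13e^x,
\]
and $|\im f_h(x)|\le\eps e^{x/2}$. Thus there is a unique $\eta(x)\in[-\frac14,\frac14]$ such that $f_h(x+i\eta(x))$ is real. The function $\eta$ is continuous and $|\eta|\le3\eps$, so
\[
f_h(x+i\eta(x))\le x+1-0.99e^x<0.
\]
Therefore the graph of $\eta$ contains no escaping points. We join it to $(-\infty,\frac12]$ by the segment from $\frac12$ to $\frac12+i\eta(\frac12)$, which lies in $D$, and translate by $ih$ to obtain the required curve.
\end{proof}

\section{Barriers}\label{barriers}

We shall confine connected sets by means of the following observation.
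\begin{equation}\label{principle}
\parbox{0.85\textwidth}{If $C$ is connected, $B$ is closed and $f(\partial B)\cap f(C)=\emptyset$, then $C$ lies either in the interior of $B$ or in the complement of $B$.}
\end{equation}
In this section we define two families of wedges $B$ for which $f(\partial B)$ can be located. Each wedge has one roughly horizontal edge, on which $E$ is negligible, and one steep edge, on which $\xi$ and hence $\arg E$ are constant.

Put $\mu(z)=\max\{|e^z|,|E(z)|\}$. If $x\ge100$ and $y\le0$, then $\mu(z)\ge e^{\max\{x,|y|\}}$, by \eqref{E}, so
\begin{equation}\label{linear}
|z+1|\le\eps\mu(z),\quad\text{for }x\ge100,\ y\le0.
\end{equation}
We also put
\[
Z(R)=\{w:|w|\ge R,\ -1.52\le\arg w\le-0.2\},\quad R>0.
\]

The first family consists of the sets
\[
B(t)=\{z:y\le-\sigma(x),\ \xi(z)\ge t\},\quad t\in\R,
\]
which decrease as $t$ increases. We call $t$ {\it admissible} if $t\le b/2$ and $bt+\frac12\equiv-\pi/4\pmod{2\pi}$. Every interval of length $\frac14$ in $(-\infty,b/2]$ contains an admissible number.

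\begin{lemma}\label{moving}
If $t$ is admissible, then $f(\partial B(t))\subset B(t+0.9)$. If also $t\ge b/2-1$, then $f(\partial B(t))\subset Z(e^{b/3})$.
\end{lemma}

\begin{proof}
Let $z\in\partial B(t)$. If $y=-\sigma(x)$, then $f(z)\in B(t+0.9)$, by Lemma~\ref{strip}(a) and~(b).

Otherwise $\xi(z)=t$ and $y\le-\frac14$, so $\arg E(z)=-\pi/4$. We claim that
\begin{equation}\label{cone}
-\tfrac32\le\arg(e^z+E(z))\le-\tfrac14\quad\text{and}\quad|e^z+E(z)|\ge\tfrac12\mu(z).
\end{equation}
If $y\ge-\frac32$, then both summands lie in this sector, whose angle is less than $\pi/2$, so \eqref{cone} holds. If $y<-\frac32$, then \eqref{cone} follows from
\[
\log\left|\frac{e^z}{E(z)}\right|=\frac t2-\frac y{4b}+b(y+1)\le1-\frac b4.
\]
By \eqref{cone}, the number $v=e^z+E(z)$ satisfies $\re v\ge0$, $\im v\le0$ and $\xi(v)\ge0$. Since $\sigma$ is non-increasing, $f(z)=z+1+v$ lies in $B(t+1)$.

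Finally, suppose that $t\ge b/2-1$. On $\partial B(t)$ we have $x\ge t$. On the horizontal edge $y=-\frac14$ and $|E(z)|\le\eps|e^z|$, and on the other edge \eqref{cone} holds. So the second statement follows from \eqref{linear} and the fact that $\mu(z)\ge e^t$.
\end{proof}

The wedges of the second family have their vertices close to the line on which $|E(z)|=|e^z|$.

\begin{lemma}\label{wedge}
For each $h\le-2$ there exists $\tau(h)\le2b|h|$ such that the set
\[
V(h)=\{z:y\le h,\ \xi(z)\ge\tau(h)\}
\]
has the following properties.
\begin{itemize}
\item[(a)] If $z\in\partial V(h)$, then $|\arg(e^{-ih}f(z))|\le\frac1{20}$ and $|f(z)|\ge\frac12e^{b|h|}$.
\item[(b)] $Z(50b|h|)\subset V(h)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{E}, we can choose $v=x_0+ih$ such that
\[
0\le x_0-2b(|h|-1)-\frac b{50}\le1\quad\text{and}\quad\arg E(v)\equiv h\pmod{2\pi}.
\]
Then $b|h|\le x_0\le2b|h|$. We put $\tau(h)=\xi(v)\le x_0$, so that $v$ is the vertex of $V(h)$. The function
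\[
\ell(z)=\log|E(z)/e^z|=-\tfrac12x-b(y+1)
\]
satisfies $-\frac b{100}-\frac12\le\ell(v)\le-\frac b{100}$.

On the horizontal edge of $V(h)$ we have $\arg e^z=h$ and $\ell(z)\le-10$. The other edge consists of the points $z=v+s(\frac1{2b}-i)$, $s\ge0$, where
\[
\arg E(z)\equiv h,\qquad\arg e^z\equiv h-s,\qquad\ell(z)=\ell(v)+s\left(b-\frac1{4b}\right).
\]
For $s\le\frac1{40}$ both arguments lie in $[h-\frac1{40},h]$, and for $s>\frac1{40}$ we have $\ell(z)\ge10$. In all cases, therefore, $e^z+E(z)$ has argument within $\frac1{40}$ of $h$ and modulus at least $0.99\mu(z)$. Since $\mu(z)\ge e^{x_0}$, part~(a) follows from \eqref{linear}.

Part~(b) holds because $\xi(w)\ge|w|/25$ and $\im w\le-|w|/25$ whenever $-1.52\le\arg w\le-0.2$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

We first choose an escaping point $z_0$. We then locate the images of the component of $I(f)$ that contains it, and finally we show that this component is $\{z_0\}$.

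\subsection*{The orbit}
Fix an integer $m_0\ge e^{50}$. The orbit of $z_0$ will consist of consecutive stages, one for each $m\ge m_0$. When discussing stage $m$ we write
\[
h_j=-2\pi j,\ \text{ for }0\le j\le m,\qquad h_{m+1}=-2\pi m-\pi.
\]
By \eqref{asymp}, we can choose $r_m\ge20bm$ such that
\begin{equation}\label{rm}
|f(z)e^{-z}-1|,\ |f'(z)e^{-z}-1|\le\tfrac1{100},\quad\text{for }x\ge r_m,\ |y|\le2\pi m+4.
\end{equation}
It follows that
\begin{equation}\label{right}
\re f(z)\ge r_m\ \text{ and }\ \xi(f(z))\ge r_m,\quad\text{for }z\in S(h_j),\ x\ge r_m,\ 0\le j\le m.
\end{equation}

From \eqref{asymp} and Rouch\'e's theorem we also obtain the following.
\begin{equation}\label{rouche}
\parbox{0.85\textwidth}{Let $h\in\pi\Z$ and $H>0$. If $|\im w|\le H$ and $e^{ih}\re w$ is positive and large enough, then $w$ has a preimage within distance $\frac1{10}$ of $\log|w|+ih$.}
\end{equation}
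So we can choose numbers $X_m\ge m$ such that, with
\[
K_m=\{z\in\overline{\Sigma}_0:X_m\le x\le e^{2X_m}\},
\]
every point $w\in K_{m+1}$ has a preimage within distance $\frac1{10}$ of $\log|w|+2\pi im$, and such that
\begin{equation}\label{Xm}
|f(z)|<X_{m+1}-1,\quad\text{for }0\le x\le r_m,\ |y-2\pi m|\le4.
\end{equation}

We say that an orbit $(z_n)$ {\it performs stage $m$} between the times $n_m$ and $n_{m+1}$ if $z_{n_m}\in K_m$, $z_{n_{m+1}}\in K_{m+1}$, and there is a time $p_m$, with $n_m\le p_m<n_{m+1}-m-2$, such that
\begin{itemize}
\item[(i)] $z_n\in\overline\Sigma_0$, for $n_m\le n\le p_m$;
\item[(ii)] $|\im z_{p_m+j}-h_j|\le\frac1{10}$, for $1\le j\le m+1$;
\item[(iii)] $z_n\in\overline\Sigma_m$, for $p_m+m+2\le n<n_{m+1}$.
\end{itemize}

\begin{lemma}\label{stage}
For all $m\ge m_0$ and $N>0$ there exists $L>0$ such that every point of $K_{m+1}$ is the last point of a finite orbit that performs stage $m$, with $p_m-n_m\ge N$ and $n_{m+1}-n_m\le L$.
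\end{lemma}

\begin{proof}
We construct the orbit backwards from $w\in K_{m+1}$, using a large parameter $Y$. Take the preimage of $w$ in $\Sigma_m$ provided by the choice of $X_{m+1}$. By Lemma~\ref{strip}(a) and~(c), we can take further preimages in $\Sigma_m$ until the real part first falls below $-Y$. It is then at least $-Y-4$, by \eqref{small}.

If $Y$ is large, then \eqref{rouche} gives successive preimages within $\frac1{10}$ of the lines $y=h_{m+1},\,y=h_m,\ldots,\,y=h_0$. The last of these lies in $\Sigma_0$, and its real part tends to $\infty$ with $Y$, uniformly in $w$.

We continue to take preimages in $\Sigma_0$ until the real part is first at most $e^{2X_m}$. By \eqref{small}, the point reached lies in $K_m$, and the number of these last steps tends to $\infty$ with $Y$, uniformly in $w$. Fix $Y$ so that this number is at least $N$. The total number of steps is then bounded independently of $w$, by Lemma~\ref{strip}(a).
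\end{proof}

We now choose $N_m$ and $L_m$ inductively, for $m\ge m_0$. Put
\[
\rho_m=\max\{|f^n(w)|:|w|\le m,\ 0\le n\le L_{m_0}+\dots+L_{m-1}\}
\]
and
\begin{equation}\label{Nm}
N_m=b+4\rho_m+2r_m+me^{2X_{m+1}},
\end{equation}
and let $L_m$ be given by Lemma~\ref{stage} with $N=N_m$.

For each $M$, Lemma~\ref{stage} gives a point of $K_{m_0}$ whose orbit performs stages $m_0,\dots,M$ in succession, starting at time $n_{m_0}=0$, with
\begin{equation}\label{times}
p_m-n_m\ge N_m\quad\text{and}\quad n_{m+1}-n_m\le L_m.
\end{equation}
The set $K_{m_0}$ is compact, the conditions defining a stage are closed, and each of the times $n_m$, $p_m$ has only finitely many possible values. A diagonal argument therefore gives a point $z_0\in K_{m_0}$ whose orbit $z_n=f^n(z_0)$ performs every stage $m\ge m_0$ in succession and satisfies \eqref{times}.

By Lemma~\ref{strip}(a), we have $\re z_n\ge X_m$ in part~(i) of stage $m$, and $\re z_{p_m}\ge0.9N_m\ge r_m$. So, by \eqref{right},
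\begin{equation}\label{zright}
\re z_{p_m+j}\ge r_m\quad\text{and}\quad\xi(z_{p_m+j})\ge r_m,\quad\text{for }1\le j\le m+1.
\end{equation}
Hence $|z_n|\ge m$ throughout stage $m$, and so $z_0\in I(f)$.

\subsection*{The images of the component}
Let $C$ be the component of $I(f)$ that contains $z_0$. Each set $C_n=f^n(C)$ is a connected subset of $I(f)$ that contains $z_n$. In stage $m$ we write $q_m=n_{m+1}-1$ and
\[
W_j=V(h_j+\tfrac14)\setminus V(h_j-\tfrac14),\quad1\le j\le m+1.
\]
Since $\tau(h_j\pm\frac14)\le20bm\le r_m$, we have
\begin{equation}\label{gap}
\{z\in W_j:\xi(z)\ge r_m\}=\{z:h_j-\tfrac14<y\le h_j+\tfrac14,\ \xi(z)\ge r_m\}.
\end{equation}
In particular $z_{p_m+j}\in W_j$, by \eqref{zright}.

\begin{lemma}\label{confine}
For every $m\ge m_0$, the following hold.
\begin{itemize}
\item[(a)] $C_{p_m+j}\subset W_j$, for $1\le j\le m+1$.
\item[(b)] $C_{p_m-k}\subset\{z:y<\sigma(x)\}\setminus B(\frac12(b-k))$, for $0\le k\le p_m-n_m$.
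\item[(c)] $C_{q_m}\subset\{z:x>50,\ |y-2\pi m|<4\}$.
\item[(d)] $C_n\subset\Sigma_m$, for $p_m+m+2\le n<q_m$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{walls},
\begin{equation}\label{coarse}
C_n\subset\{z:|y-2\pi m|<4\},\quad\text{for }p_m+m+2\le n\le q_m.
\end{equation}
From here we work backwards in time, using \eqref{principle}.

(a) Let $h=h_{m+1}\pm\frac14$. On $\partial V(h)$ we have $|\im f|\ge\frac12e^{b|h|}\sin0.2>2\pi m+4$, by Lemma~\ref{wedge}(a). So \eqref{coarse} and \eqref{principle} give the case $j=m+1$.

Suppose that $1\le j\le m$ and $C_{p_m+j+1}\subset W_{j+1}$. By Lemma~\ref{wedge}, $f(\partial V(h_j+\frac14))$ lies in the upper half-plane and, with $h=h_j-\frac14$,
\[
f(\partial V(h))\subset Z(\tfrac12e^{b|h|})\subset Z(100b|h|)\subset V(h_{j+1}-\tfrac14),
\]
since $|h_{j+1}-\frac14|\le2|h|$. Neither image meets $W_{j+1}$, so $C_{p_m+j}\subset W_j$.

(b) By Lemma~\ref{strip}(b), the closed set $U=\{z:y\ge\sigma(x)\}$ satisfies $f(\partial U)\subset U$. It does not meet $W_1$, and none of the points $z_{p_m-k}$ is in its interior. So, by induction, none of the sets $C_{p_m-k}$ meets $U$.

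For each $k$, choose an admissible $t_k\in[\frac12(b-k)-\frac14,\frac12(b-k)]$. By Lemmas~\ref{moving} and~\ref{wedge}(b),
\[
f(\partial B(t_0))\subset V(h_1-\tfrac14),\qquad f(\partial B(t_k))\subset B(t_k+0.9)\subset B(t_{k-1}),\quad k\ge1.
\]
The point $z_{p_m-k}$ is not in the interior of $B(t_k)$. So, by part~(a) and induction, $C_{p_m-k}$ does not meet $B(t_k)$, which contains $B(\frac12(b-k))$.

(c) If $x\le50$ and $|y-2\pi m|<4$, then $\im f(z)>\frac12$, by \eqref{small} and the choice of $m_0$. But $f(C_{q_m})=C_{n_{m+1}}$ lies in $\{z:y<\frac12\}$, by part~(b) for stage $m+1$. So the claim follows from \eqref{coarse}.

(d) If $z\in\partial\Sigma_m$ and $|\im f(z)-2\pi m|<4$, then $e^x<20$, by Lemma~\ref{strip}(b), so $\re f(z)<50$, by \eqref{small}. Thus $f(\partial\Sigma_m)$ meets neither the half-strip in part~(c) nor, by Lemma~\ref{strip}(b), the set $\Sigma_m$. Part~(d) follows by downward induction, on applying \eqref{principle} to $\C\setminus\Sigma_m$.
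\end{proof}

\subsection*{The component is a point}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $C\ne\{z_0\}$. Then $C$ is uncountable, so it contains a point $w_0$ whose orbit $w_n=f^n(w_0)$ satisfies
\[
\delta_n=w_n-z_n\ne0,\quad\text{for all }n\ge0.
\]
From now on $m$ is so large that $m\ge|w_0|$ and $|w_n|>8$ for all $n\ge n_m$. This is possible because $w_0\in I(f)$.

First we show that $w_n$ follows $z_n$ through stage $m$. By \eqref{times}, $|w_{n_m}|\le\rho_m$. So, by \eqref{Nm}, the inequality
\begin{equation}\label{front}
\xi(w_n)\ge\tfrac12\bigl(b-(p_m-n)\bigr)
\end{equation}
holds for $n=n_m$. If it holds for some $n$ with $n_m\le n\le p_m$, then $w_n\in\Sigma_0$, by Lemma~\ref{confine}(b), and so it holds for $n+1$, by Lemma~\ref{strip}(a). Thus $w_n\in\Sigma_0$ for $n_m\le n\le p_m$, and
\[
\re w_{p_m}\ge-\rho_m+0.9N_m\ge r_m.
\]
If $\re w_n<1$ for some $n$ in this range, then the last such point has real part greater than $-7$, by \eqref{small}, and hence modulus less than $8$. This has been excluded, so
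\begin{equation}\label{wright}
w_n\in\Sigma_0\quad\text{and}\quad\re w_n\ge1,\quad\text{for }n_m\le n\le p_m.
\end{equation}
Next, \eqref{right}, \eqref{gap} and Lemma~\ref{confine}(a) show inductively that
\[
w_{p_m+j}\in S(h_j)\quad\text{and}\quad\re w_{p_m+j}\ge r_m,\quad\text{for }0\le j\le m+1.
\]
For the rest of the stage, $w_n$ is located by Lemma~\ref{confine}(c) and~(d). In particular,
\begin{equation}\label{imdelta}
|\im\delta_n|\le5,\quad\text{for }n_m\le n\le q_m.
\end{equation}

For $n_m\le n<q_m$, the ratio $\delta_{n+1}/\delta_n$ is the mean value of $f'$ on the segment from $z_n$ to $w_n$. By Lemma~\ref{strip}(a) and \eqref{rm}, its argument is within $0.6$ of $0$, except for $n=p_m+m+1$, when it is within $0.6$ of $\pi$. Its modulus is at least $2$ for $n\le p_m+m+1$, and Lemma~\ref{nocontr} applies to the remaining steps. Hence
\begin{equation}\label{growth}
|\delta_{q_m}|\ge2^{N_m}|\delta_{n_m}|\quad\text{and}\quad|\delta_n|\ge|\delta_{n_m}|,\ \text{ for }n_m\le n\le q_m.
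\end{equation}
If $|\delta_{n_m}|\ge100$, then each of these numbers $\delta_n$ has argument within $0.06$ of $0$ or $\pi$, by \eqref{imdelta} and \eqref{growth}. So the sign of $\re\delta_n$ changes exactly once, and
\begin{equation}\label{reverse}
\re\delta_{n_m}\ge100\quad\text{implies that}\quad\re\delta_{q_m}<0.
\end{equation}

Now consider the last step of the stage, from time $q=q_m$ to time $q+1=n_{m+1}$. By Lemma~\ref{confine}(c), \eqref{Xm} and Lemma~\ref{strip}(a),
\begin{equation}\label{zq}
r_m<\re z_q\le e^{2X_{m+1}}\quad\text{and}\quad\re w_q>0.
\end{equation}
We claim that
\begin{equation}\label{last1}
|\delta_{n_{m+1}}|\ge\min\{1,|\delta_{q_m}|\}.
\end{equation}
Indeed, if $|\delta_{q+1}|<1$, then $\re w_q>r_m$, by \eqref{Xm}, and so $|e^{\delta_q}-1|<0.03$, by \eqref{rm}. In view of \eqref{imdelta}, this gives $|\delta_q|<0.1$. Since $|\im z_q-2\pi m|\le\frac14$, both $z_q$ and $w_q$ lie in the half-strip $\{z\in S(2\pi m):x\ge1\}$, where $\re f'\ge2$. This proves \eqref{last1}.

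Also, if $\re\delta_q\ge1$, then $|w_{q+1}|\ge2|z_{q+1}|$, by \eqref{rm} and \eqref{zq}. Since $z_{q+1}\in K_{m+1}$, and \eqref{wright} holds for stage $m+1$, we see that
\begin{equation}\label{last2}
\re\delta_{q_m}\ge1\quad\text{implies that}\quad\re\delta_{n_{m+1}}\ge100.
\end{equation}

By \eqref{growth} and \eqref{last1}, the numbers $|\delta_{n_m}|$ are bounded away from $0$. Hence, by \eqref{growth} and \eqref{Nm},
\[
|\delta_{q_m}|\ge e^{2X_{m+1}}+10,\quad\text{for all large }m.
\]
But $\re\delta_{q_m}>-e^{2X_{m+1}}$, by \eqref{zq}, and $|\im\delta_{q_m}|\le5$. So $\re\delta_{q_m}\ge1$ for all large~$m$. Then \eqref{last2} and \eqref{reverse} give $\re\delta_{q_{m+1}}<0$ for all large $m$, which is a contradiction. Thus $C=\{z_0\}$.

It remains to prove density. A point that forms a component of $I(f)$ lies in $\partial I(f)=J(f)$. Each of its preimages also forms a component, since $f$ is not constant on any connected set with more than one point. As $X_{m_0}$ can be taken arbitrarily large, we may assume that $z_0$ is not the possible exceptional point of $f$. Its backward orbit is then dense in $J(f)$; see~\cite{wB93}.
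\end{proof}

\section{Proof of Theorem~\ref{strong}}\label{proofstrong}

In this section $g(z)=z+c+e^z$, where $c\ge0$. This function commutes with translation by $2\pi i$, and it preserves each of the lines that make up $\Lambda=\R+2\pi i\Z$. On $\R$ it is an increasing homeomorphism with $g(x)>x$ and $g'(x)>1$, and we denote its inverse by $G$. In the strip $T=\{z:|y|\le\pi/2\}$ we have
\begin{equation}\label{T}
\re g'(z)\ge1,\qquad\re g(z)\ge x,\qquad|\im g(z)|\ge(1+\tfrac12e^x)|y|.
\end{equation}

We first show that curves of escaping points cannot cross $\Lambda$. For a related result about exponential maps, see~\cite{FRS}.

\begin{lemma}\label{nocross}
A curve $\gamma:[0,1]\to I(g)$ that meets $\Lambda$ is contained in $\Lambda$.
\end{lemma}

\begin{proof}
Call $t$ a {\it contact} of a curve if the curve maps $t$, but no neighbourhood of $t$, into $\Lambda$. Near each point of $\Lambda$ the sets $\Lambda$ and $g^{-1}(\Lambda)$ agree, so a contact of $g^n\circ\gamma$ is also a contact of $g^{n+1}\circ\gamma$. We claim that every neighbourhood of a contact $t$ of $g^n\circ\gamma$ contains a contact $t'$ of $g^{n'}\circ\gamma$, for some $n'>n$, such that $g^{n'}(\gamma(t'))\in[0,g(0)]$.

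Let $g^n(\gamma(t))$ lie on the line $y=2\pi j$. Take $R\ge3$ so large that $|g(z)e^{-z}-1|<\frac12$ in $P(2\pi)$, where $P(a)=\{z:x>R,\ |y-2\pi j|\le a\}$. After increasing $n$, we can find an arbitrarily short interval $J$ with endpoint $t$ such that $g^n(\gamma(J))$ lies in $P(\pi/2)$ but not in its middle line. By \eqref{T}, on $P(\pi/2)$ the map $g$ does not decrease real parts and it multiplies distances from the middle line by more than $4$. So, after increasing $n$ and shortening $J$, we may assume that $g^n(\gamma(J))$ joins the middle line to a horizontal edge within $P(\pi/2)$. After shortening $J$ once more, $g^{n+1}(\gamma(J))$ does the same within $P(2\pi)$.

A continuous argument of $g^{n+2}\circ\gamma$ on $J$ then starts within $\pi/6$ of $0$ and ends within $\pi/6$ of $\pm2\pi$. The first parameter $t'$ at which it equals $\pm\pi$ is a contact of $g^{n+2}\circ\gamma$. The corresponding point is real and negative, so its orbit enters $[0,g(0)]$. This proves the claim.

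If $\gamma$ meets $\Lambda$ but is not contained in it, then $\gamma$ has a contact. The claim gives nested closed intervals $J_k$ and times $n_k\to\infty$ such that $|g^{n_k}\circ\gamma|\le g(0)+1$ on $J_k$. So $\gamma$ contains a non-escaping point, which is a contradiction.
\end{proof}

Next we define some inverse branches. By \eqref{T}, $g$ does not decrease distances between points of $T$, and it maps $T$ onto $\{z:|y|\le\pi/2+e^{x-c}\}$. The inverse $\varphi:g(T)\to T$ is $1$-Lipschitz and agrees with $G$ on $\R$. By Rouch\'e's theorem, in a half-plane $\{w:\im w>R_0\}$ there is a branch $\psi$ of $g^{-1}$ such that $|\psi(w)-\log w|<1$, with the principal logarithm, and hence $\psi'(w)=O(1/|w|)$.

Let $S=\{z:|y|\le2\pi\}$. Fix $m\in\N$ so large that $G^2(m)\ge0$ and that $z\mapsto\psi(z+2\pi im)$ is a $\frac12$-Lipschitz map from $S$ into $g(T)$. For $N\ge1$, put
\[
\Phi_N(z)=\varphi^N(\psi(z+2\pi im)).
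\]
Then $\Phi_N:S\to T$ is $\frac12$-Lipschitz and $g^{N+1}(\Phi_N(z))=z+2\pi im$. For real $x$, both $\psi(x+2\pi im)$ and $G(|x|+m)$ are of the form $\log(|x|+m)+O(1)$. So there is a constant $K_0$, independent of $N$, such that
\begin{equation}\label{model}
|\Phi_N(x)-G^{N+1}(|x|+m)|\le K_0,\quad\text{for }x\in\R.
\end{equation}

By a {\it zigzag of height $d$} we mean a $1$-Lipschitz function on $[0,\infty)$ that increases from $0$ to $d$, then decreases to $0$, and then increases to $\infty$.

\begin{lemma}\label{zigzag}
There exists $K\ge\pi$ with the following property. For every $d>0$ there are $N,N'\ge1$ and an even function $\Psi:\R\to\R$ such that $|\Psi|$ is a zigzag on $[0,\infty)$, with height in $[d,d+K]$, and
\[
|\Phi_N(\Phi_{N'}(x))-\Psi(x)|\le K,\quad\text{for }x\in\R.
\]
\end{lemma}

\begin{proof}
The numbers $a_N=-G^{N+1}(m)$ increase from $a_1\le0$ to $\infty$, in steps of size at most $\Delta=c+e^m$. Choose $N$ with $d\le a_N\le d+\Delta$, put $u(x)=G^{N+1}(|x|+m)$, and let $s$ be the positive zero of $u$. Then choose $N'$ with $s\le a_{N'}\le s+\Delta$, and put
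\[
v(x)=G^{N'+1}(|x|+m)+a_{N'}-s,\qquad\Psi=u\circ v.
\]
On $[0,\infty)$ the function $v$ increases from $-s$ to $\infty$. So $\Psi$ decreases from $0$ to $-a_N$ and then increases to $\infty$. By \eqref{model}, we can take $K=2K_0+\Delta+\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{strong}]
Put $A=10K$, and take a sequence of integers $j(k)$, $k\ge0$, with $0\le j(k)\le k$, in which every non-negative integer occurs infinitely often. We choose maps $\Theta_k=\Phi_N\circ\Phi_{N'}$ and functions $\Psi_k$ from Lemma~\ref{zigzag} inductively, writing
\[
H_{j,k}=|\Psi_j|\circ\dots\circ|\Psi_{k-1}|:[0,\infty)\to[0,\infty),\qquad H_{k,k}=\mathrm{id}.
\]
At step $k$ we apply the lemma with $d$ equal to the first point at which $H_{j(k),k}$ takes the value $A$. If $d_k$ is the height of $|\Psi_k|$, then
\begin{equation}\label{height}
A\le\max_{[0,d_k]}H_{j(k),k}\le A+K<2A.
\end{equation}

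Each $\Theta_k:S\to T$ is $\frac14$-Lipschitz. So, for $z\in S$ and $s\in\R$,
\begin{equation}\label{shadow}
|z-s|\le4K\quad\text{implies that}\quad|\Theta_k(z)-\Psi_k(s)|\le2K.
\end{equation}
Hence the limits $\zeta_j=\lim_{k\to\infty}\Theta_j\circ\dots\circ\Theta_k(0)$ exist, and they satisfy $\zeta_j=\Theta_j(\zeta_{j+1})\in T$ and $|\zeta_j|\le2K$. There are times $0=n_0<n_1<\cdots$ such that
\[
g^{n_k}(\zeta_0)=\zeta_k+4\pi imk,\quad\text{and}\quad\im g^n(\zeta_0)\ge4\pi mk-2\pi,\ \text{ for }n\ge n_k.
\]
So $\zeta_0\in I(g)$, and its orbit does not meet $\Lambda$.

Let $\gamma:[0,1]\to I(g)$ be a curve with $\gamma(0)=\zeta_0$, and put $\gamma_k=g^{n_k}\circ\gamma-4\pi imk$. By Lemma~\ref{nocross}, $\gamma_k$ does not meet $\Lambda$, so it lies in $S$. The curves $\gamma_k$ and $\Theta_k\circ\gamma_{k+1}$ have the same initial point and the same image under $g^{n_{k+1}-n_k}$, which is locally injective at each point of $\Theta_k(S)$. Hence
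\begin{equation}\label{lift}
\gamma_k=\Theta_k\circ\gamma_{k+1},\quad\text{for }k\ge0.
\end{equation}
In particular $\gamma_k$ lies in $T$. The function $x_k(t)=\re(\gamma_k(t)-\zeta_k)$ therefore satisfies $x_k(0)=0$ and $|\gamma_k-x_k|\le4K$. By \eqref{shadow}, \eqref{lift} and the evenness of the functions $\Psi_k$,
\begin{equation}\label{track}
\bigl|\,|\gamma_j(t)|-H_{j,k}(|x_k(t)|)\bigr|\le2K,\quad\text{for }k>j,\ 0\le t\le1.
\end{equation}

We say that a continuous function $H$ {\it has $\nu$ rises} if there are points $0\le s_1<t_1<\dots<s_\nu<t_\nu$ such that $H(s_i)=0$, $H(t_i)=A$, and $H<2A$ on $[0,t_\nu]$. Suppose that $H$ has $\nu$ rises, that $r\ge0$ is continuous with $r(0)=0$, and that $H\circ r$ takes the value $2A$. Then $H\circ r$ also has $\nu$ rises, as we see from the first times at which $r$ reaches $s_1,t_1,\dots,t_\nu$.

Thus, if $H_{j,k}$ has $\nu$ rises, then so does $H_{j,k+1}=H_{j,k}\circ|\Psi_k|$. If moreover $j(k)=j$, then $H_{j,k+1}$ has $\nu+1$ rises. Indeed, by \eqref{height}, it rises once and stays below $2A$ on the first two branches of the zigzag $|\Psi_k|$, and the third branch gives $\nu$ further rises. So, for fixed $j$, the number of rises of $H_{j,k}$ tends to $\infty$ with $k$.

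Suppose that $|\gamma_j(t)|\ge2A+2K$ for some $j$ and $t$. By \eqref{track}, each function $H_{j,k}\circ|x_k|$, $k>j$, then takes the value $2A$. By \eqref{track} again, $|\gamma_j|$ passes from at most $2K$ to at least $8K$ on arbitrarily many disjoint intervals, which contradicts uniform continuity. Hence $|\gamma_j|\le22K$ for all $j$. By \eqref{lift}, the diameter of $\gamma$ is at most $44K/4^j$ for all $j$, so $\gamma$ is constant.

The same conclusion holds for $\zeta_0+2\pi i$ and for all iterated preimages of these two points. Density follows as in the proof of Theorem~\ref{main}.
\end{proof}

\end{document}
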